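\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-energy solutions under the Pohozaev condition]{Rigidity and stability for non-energy solutions to $\Delta_p u+f(u)=0$ under the Pohozaev condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<n$ and let $f$ be a positive continuous nonlinearity with primitive $F$. If $sf(s)\le \frac{np}{n-p}F(s)$, the Pohozaev identity excludes all finite-energy positive solutions of $\Delta_pu+f(u)=0$ in $\R^n$, except for the Talenti bubbles. We prove that the same is true for all positive solutions, with no assumption on their energy, size, or behavior at infinity. To our knowledge, this is new even for the Laplacian.

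We then perturb the equation by a measurable coefficient and obtain quantitative versions of this result in terms of the oscillation of the coefficient.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The theorems of Gidas \& Spruck~\cite{gs} and Caffarelli, Gidas \& Spruck~\cite{cgs} describe all positive solutions of $\Delta u+u^r=0$ in $\R^n$ for $1<r\le\frac{n+2}{n-2}$, without any hypothesis at infinity. This paper addresses the same question for
\begin{equation}\label{eq:main}
\Delta_pu+\kappa(x)f(u)=0\quad\text{in }\R^n,
\end{equation}
where $1<p<n$, the function $f\in C([0,+\infty))$ is non-negative, and $\kappa$ is either constant or a measurable perturbation of a constant. Solutions are always weak solutions in $W^{1,p}_\loc\cap L^\infty_\loc$.

Our starting point is the work of Ciraolo, Cozzi \& Gatti~\cite{ccg}. For $p=2$, they estimated how far the solutions of~\eqref{eq:main} are from being radial when $\kappa$ is almost constant. Their result for non-energy solutions relies on the Kelvin transform, and so requires $f(s)/s^{\frac{n+2}{n-2}}$ to be non-increasing. This restriction is already present in the unperturbed theory. Our goal is to replace it, for every $p$, by the condition that the Pohozaev identity suggests.

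We first review what is known. The two subsections that follow contain our results on rigidity and on stability.

\subsection{Liouville theorems for non-energy solutions}
Throughout the paper we write
\[
p^*\coloneqq\frac{np}{n-p},\qquad \nu\coloneqq\frac{n-p}{p},\qquad \gamma\coloneqq\frac{n-p}{p-1},\qquad F(s)\coloneqq\int_0^sf(t)\,dt .
\]
The \emph{Talenti bubbles} are the functions
\[
U[z,\lambda](x)\coloneqq\left(\frac{\lambda^{\frac1{p-1}}\,n^{\frac1p}\,\gamma^{\frac{p-1}{p}}}{\lambda^{\frac p{p-1}}+|x-z|^{\frac p{p-1}}}\right)^{\!\nu},\qquad z\in\R^n,\ \lambda>0 .
\]

\begin{theoremA}
Every positive solution of $\Delta_pu+u^{p^*-1}=0$ in $\R^n$ is a Talenti bubble.
\end{theoremA}

For $p=2$ this is due to~\cite{cgs}; see also~\cite{gnn,cl}. For $p\ne2$ it was proved for finite-energy solutions in~\cite{dmms,vet,sciu}, for some ranges of $p$ in~\cite{cmr,ou}, and in full generality in the recent preprint of Zhang~\cite{zhang}. We will use Theorem~A as an input.

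For general $f$, the classical results are based on the hypothesis that
\begin{equation}\label{eq:mono}
s\mapsto f(s)/s^{p^*-1}\ \text{ is non-increasing}.
\end{equation}
For $p=2$ the Liouville theorem under~\eqref{eq:mono} is due to Bianchi~\cite{bia} and Li \& Zhang~\cite{lz}. For general $p$, Serrin \& Zou~\cite{sz} worked with a subcritical version of~\eqref{eq:mono}, and Zhang~\cite{zhang} treated the case where the quotient in~\eqref{eq:mono} is also bounded.

For finite-energy solutions much less is needed. By the Pohozaev identity~\cite{poh}, it suffices that
\begin{equation}\label{eq:P}
sf(s)\le p^*F(s)\quad\text{for every }s>0,
\end{equation}
that is, that $F(s)/s^{p^*}$ be non-increasing. The difficulty in extending this to arbitrary solutions lies in the boundary terms of the identity. Quittner \& Souplet~\cite{qs} controlled them for $p=2$ under further restrictions on $f$, and their paper compares the reach of the various methods. For the Lane-Emden system with pure powers, non-existence below the Pohozaev threshold has recently been established in~\cite{oai}.

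\subsection{Rigidity under the Pohozaev condition}
Our main result is that~\eqref{eq:P} alone is enough.

\begin{theorem}\label{th:main}
Let $1<p<n$ and let $f\in C([0,+\infty))$ be non-negative and satisfy~\eqref{eq:P}. Let $u$ be a positive solution of
\begin{equation}\label{eq:auto}
\Delta_pu+f(u)=0\quad\text{in }\R^n
\end{equation}
with $\inf u=0$. Then there exist $c>0$, $z\in\R^n$, and $\lambda>0$ such that
\[
f(s)=c\,s^{p^*-1}\ \text{ for }0\le s\le\sup u\qquad\text{and}\qquad u=c^{-\frac1{p^*-p}}\,U[z,\lambda].
\]
The condition $\inf u=0$ holds automatically if $f>0$ in $(0,+\infty)$.
\end{theorem}

In particular, if $f$ is positive and satisfies~\eqref{eq:P}, then~\eqref{eq:auto} has a positive solution if and only if $f$ is a multiple of the critical power near the origin.

Condition~\eqref{eq:mono} implies~\eqref{eq:P}, but the latter is far weaker, as it places no restriction on $f'$. For instance, it holds for $f(s)=s^r\phi(s)$ with $0<r<p^*-1$ and any continuous $\phi$ taking values in $[1,\frac{p^*}{r+1}]$. The constant $p^*$ cannot be increased. Indeed, if $f>0$ satisfies the reverse of~\eqref{eq:P} in $(0,s_0)$, the Pohozaev identity in balls shows that the radial solutions with $0<u(0)<s_0$ never vanish.

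The proof rests on an inequality which appears to be new: if $u$ is a positive supersolution with $\inf u=0$, then
\begin{equation}\label{eq:key}
p^*\int_{\R^n}F(\phi)\,dx\le\int_{\R^n}|\nabla\phi|^p\,dx\quad\text{for every }\phi\in\mathcal D^{1,p}(\R^n)\text{ with }0\le\phi\le u .
\end{equation}
Here $\mathcal D^{1,p}(\R^n)$ is the space of functions in $L^{p^*}$ with gradient in $L^p$. For $f(s)=s^r$ with $r\ge p-1$, Picone's inequality gives~\eqref{eq:key} with $r+1$ in place of $p^*$. The improved constant makes~\eqref{eq:key} a one-sided Pohozaev identity which can be localized.

To prove~\eqref{eq:key} we compare, across a hyperplane, the stress tensor of a function with that of a solution lying below both the function and its reflection. This idea is not ours: such a comparison is used to prove symmetry by Catino, Monticelli \& Roncoroni~\cite{cmr2}. We also use the doubling argument of Pol\'a\v cik, Quittner \& Souplet~\cite{pqs}.

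\subsection{Quantitative results for the perturbed equation}
We now turn to~\eqref{eq:main}. As in~\cite{ccg}, the deficit is the oscillation of $\kappa$. After a dilation we may suppose that
\begin{equation}\label{eq:kappa}
1\le\kappa\le1+\delta\quad\text{a.e. in }\R^n.
\end{equation}
Since~\eqref{eq:key} only requires a supersolution, no regularity of $\kappa$ is needed. When~\eqref{eq:P} holds with a margin, the Liouville theorem persists for an explicit range of $\delta$.

\begin{theorem}\label{th:pinch}
Let $f\in C([0,+\infty))$ be positive in $(0,+\infty)$ and satisfy $sf(s)\le\theta F(s)$ for all $s>0$. If~\eqref{eq:kappa} holds and $(1+\delta)\,\theta<p^*$, then~\eqref{eq:main} has no positive solution.
\end{theorem}

For $f(s)=s^r$ the condition reads $\sup\kappa/\inf\kappa<p^*/(r+1)$. Some restriction is necessary, as shown by Taliaferro~\cite{tal}, who studied this problem for $p=2$. We do not claim that our constant is optimal.

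The next result concerns nonlinearities that are critical at the origin, a class containing the positive nonlinearities of~\cite[Theorem~1.2]{ccg}. Solutions may now exist. We show that they force $f$ to be close to the critical power, with an error linear in $\delta$. Set $G(s)\coloneqq F(s)/s^{p^*}$.

\begin{theorem}\label{th:linear}
Let $f\in C([0,+\infty))$ be positive in $(0,+\infty)$ and satisfy~\eqref{eq:P}. Assume that $f(s)/s^{p^*-1}$ has a finite positive limit as $s\to0$, and let $C_0>0$. There exists $C$, depending only on $n$, $p$, $f$, and $C_0$, such that, if~\eqref{eq:kappa} holds and $u$ is a positive solution of~\eqref{eq:main} with $M\coloneqq\sup u\le C_0$, then
\[
0\le G(M/4)-G(M/2)\le C\delta .
\]
\end{theorem}

No decay is assumed. For $f(s)=s^{p^*-1}/(1+s^b)$ with $b>0$, we obtain $\sup u\le C\delta^{1/b}$. This rate is sharp, since each bubble $U$ solves~\eqref{eq:main} with $\kappa=1+U^b$. For the pure critical power the statement is empty; for the stability of energy solutions in that case, see~\cite{cfm,fg,dsw}.

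Finally, Theorem~\ref{th:main} yields a priori bounds by the usual blow-up method.

\begin{corollary}\label{cor}
Let $f\in C([0,+\infty))$ be non-negative, and positive and of class $C^1$ in $[1,+\infty)$. Assume that, for some $A>0$ and $p<\theta_0\le\theta_1<p^*$,
\[
\theta_0F(s)\le sf(s)\le\theta_1F(s)\quad\text{and}\quad s|f'(s)|\le Af(s)\quad\text{for }s\ge1 .
\]
\begin{enumerate}
\item[(i)] Every positive solution of $\Delta_pu+f(u)=0$ in an open set $\Omega$ satisfies $F(u)\le Cu^p\big(1+\dist(\cdot,\partial\Omega)^{-p}\big)$ in $\{u\ge1\}$, with $C=C(n,p,f)$.
\item[(ii)] If $p=2$ and $\Omega$ is smooth and bounded, the positive solutions vanishing on $\partial\Omega$ are bounded by a constant depending only on $n$, $f$, and $\Omega$.
\end{enumerate}
\end{corollary}

Part (ii) requires neither the convexity of $\Omega$ nor the monotonicity~\eqref{eq:mono} which de Figueiredo, Lions \& Nussbaum~\cite{dln} assume in non-convex domains.

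\section{Proof of Theorem~\ref{th:main}}\label{sec:2}
\renewcommand\thesubsection{\bfseries Step \arabic{subsection}}

\noindent
We will use the following standard facts.

\smallskip
\noindent(a) Locally bounded solutions of $-\Delta_pu=g\in L^\infty_\loc$ satisfy $C^{1,\alpha}$ estimates, in the interior and up to smooth portions of the boundary with $C^{1,\beta}$ data~\cite{tolk,lieb}. Non-negative $p$-superharmonic functions satisfy the weak Harnack inequality, and non-negative solutions of $|\Delta_pu|\le Cu^{p-1}$ the Harnack inequality~\cite{tru}. Where $f$ is a power and the gradient does not vanish, positive solutions of~\eqref{eq:auto} are analytic, and ordered solutions obey the strong maximum principle and Hopf's lemma.

\smallskip
\noindent(b) The infimum of a locally equi-Lipschitz, non-negative family of supersolutions of~\eqref{eq:auto} is a supersolution (cf.~\cite[Chapter~3]{hkm}). A minimizer of the energy among the functions lying between a subsolution and a supersolution is a solution (cf.~\cite[Section~I.2]{str}). Our subsolution will always be $0$.

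\smallskip
\noindent(c) Let $a(\xi)\coloneqq|\xi|^{p-2}\xi$ and $Q(s)\coloneqq nF(s)-\nu sf(s)$, so that~\eqref{eq:P} reads $Q\ge0$. For $u\in C^1$, define the continuous fields
\[
T[u]\coloneqq\nabla u\otimes a(\nabla u)+\Big(F(u)-\frac{|\nabla u|^p}p\Big)I,\qquad
P[u]\coloneqq T[u]\,x+\nu u\,a(\nabla u).
\]
If $-\Delta_pu=f(u)+g$ with $g\in L^\infty_\loc$, then by~\cite{dms}, in the sense of distributions,
\begin{equation}\label{eq:noether}
\diver T[u]=-g\nabla u,\qquad \diver P[u]=Q(u)-g\,(\nu u+x\cdot\nabla u).
\end{equation}

If $f\equiv0$, every positive solution is constant, so that $\inf u>0$. We thus assume $f\not\equiv0$. Since $G(s)=F(s)/s^{p^*}$ is non-increasing by~\eqref{eq:P}, we have $F>0$ in $(0,+\infty)$. To each height $s>0$ we associate a length and an energy,
\[
\ell(s)\coloneqq sF(s)^{-1/p},\qquad E(s)\coloneqq s^p\ell(s)^{n-p}=F(s)\ell(s)^n=G(s)^{-\nu}.
\]
The function $E$ is non-decreasing and, for $t\in(0,1]$,
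\begin{equation}\label{eq:doubling}
F(ts)\ge t^{p^*}F(s),\qquad E(ts)\ge t^nE(s).
\end{equation}

In the next two statements $u\in C^1(\R^n)$ is only assumed to be a positive supersolution, that is, $-\Delta_pu\ge f(u)$.

\begin{lemma}\label{lem:size}
Let $y\in\R^n$ and $m(r)\coloneqq\min_{\overline B_r(y)}u$. Then $r^\gamma m(r)$ is non-decreasing. If $f>0$ in $(0,+\infty)$, then $\inf u=0$. If $\inf u=0$ and $u\ge s$ in a ball of radius $R$, then $R\le C(n,p)\,\ell(s)$.
\end{lemma}

\begin{proof}
By the minimum principle, $m(|x-y|)$ is the infimum of the images of $u$ under the orthogonal maps fixing $y$. It is therefore a supersolution. Hence $\psi\coloneqq r^{n-1}|m'|^{p-1}$ satisfies $\psi'\ge r^{n-1}f(m)$ in the sense of distributions. In particular $\psi$ is non-decreasing, and
\[
m(r)\ge\int_r^\infty\big(t^{1-n}\psi(r)\big)^{\frac1{p-1}}dt=\frac{r|m'(r)|}\gamma .
\]
This is the first claim. If $f>0$ and $\inf u>0$, then $\psi\ge cr^n$ for large $r$, which contradicts the last inequality.

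For the third claim, enlarge the ball so that $m(R)=s$. For every $r>0$,
\[
F(m(r))-F(m(2r))=\int_r^{2r}f(m)|m'|\,dt\le\frac{\gamma\, m(r)}r\,r^{1-n}\psi(2r)\le C\,\frac{m(r)^p}{r^p}.
\]
Summing over $r=2^jR$, $j\ge0$, gives $F(s)\le Cs^pR^{-p}$.
\end{proof}

\begin{proposition}\label{prop:key}
Assume that $\inf u=0$ and let $\K\coloneqq\{\phi\in\mathcal D^{1,p}(\R^n)\,|\,0\le\phi\le u\}$. Then~\eqref{eq:key} holds. Moreover, the energy $\int\frac1p|\nabla\phi|^p-F(\phi)$ attains its minimum on every non-empty weakly closed subset of $\K$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the least constant such that $\int F(\phi)\le\Lambda\int|\nabla\phi|^p$ for all $\phi\in\K$.

\emph{The constant $\Lambda$ is finite.} Suppose that $u\ge s$ on half of a cube of side $L$. By the weak Harnack inequality, $u\ge cs$ in the inscribed ball. Lemma~\ref{lem:size} and~\eqref{eq:doubling} then give $L\le C\ell(s)$. Tile $\R^n$ with cubes of side $2C\ell(s)$. For $\phi\in\K$, the function $\min\{(\phi-s)_+,s\}$ vanishes on at least half of each cube, so Poincar\'e's inequality yields
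\[
F(s)\,|\{\phi\ge2s\}|\le C\int_{\{s<\phi<2s\}}|\nabla\phi|^p .
\]
Summing over $s=2^j$, $j\in\mathbb Z$, and using~\eqref{eq:doubling}, we get $\Lambda<\infty$.

\emph{Existence of minimizers.} Fix $\theta\in(0,1]$ with $\theta\Lambda<1/p$ and set $J_\theta(\phi)\coloneqq\int\frac1p|\nabla\phi|^p-\theta F(\phi)$. This functional is non-negative and coercive on $\K$. We check that it is weakly lower semicontinuous there. Let $\phi_k\rightharpoonup\phi$ in $\K$ and $\varepsilon>0$. By Hardy's inequality and the pigeonhole principle, there is an arbitrarily large $R$ such that, along a subsequence,
\[
\int_{B_{2R}\setminus B_R}\big(|\nabla\phi_k|^p+F(\phi_k)+|x|^{-p}\phi_k^p\big)\le\varepsilon .
\]
Let $\eta$ be a standard cutoff equal to $0$ in $B_R$ and to $1$ outside $B_{2R}$. The contribution of $\R^n\setminus B_R$ to $J_\theta(\phi_k)$ is at least $J_\theta(\eta\phi_k)-C\varepsilon\ge-C\varepsilon$. The contribution of $B_R$ is lower semicontinuous, since $\phi_k\le u$. Letting $R\to\infty$ and $\varepsilon\to0$ proves the claim.

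\emph{The inequality for supersolutions.} Let $v\in\K\cap C^{1,\alpha}_\loc$ satisfy $-\Delta_pv\ge\theta f(v)$. We claim that
\begin{equation}\label{eq:super}
p^*\theta\int F(v)\le\int|\nabla v|^p .
\end{equation}
In this part of the proof, $T$ is defined with $\theta F$ in place of $F$. Let $H=\{x_n>t\}$ and let $v^\sigma$ be the reflection of $v$ across $\Pi=\partial H$. Minimize $\int_H\frac1p|\nabla z|^p-\theta F(z)$ among the functions with
\[
0\le z\le\min\{v,v^\sigma\}\ \text{ in }H,\qquad z=v\ \text{ on }\Pi .
\]
A minimizer $z$ exists because $F(z)\le F(v)\in L^1$. By (a) and (b), it solves $-\Delta_pz=\theta f(z)$ and belongs to $C^1(\overline H)$. On $\Pi$, the functions $z$ and $v$ have the same tangential gradient, while $\partial_nz\le-|\partial_nv|$.

The function $\xi_n\mapsto\xi_na_n(\xi)-\frac1p|\xi|^p$ is even, with derivative $\xi_n\partial_{\xi_n}a_n(\xi)$. It is therefore strictly increasing in $|\xi_n|$. Consequently,
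\begin{equation}\label{eq:tension}
T_{nn}[v]\le T_{nn}[z]\ \text{ on }\Pi,\quad\text{with equality exactly where }\partial_nz=-|\partial_nv| .
\end{equation}
Now $T[z]$ is divergence free and integrable in $H$. Testing with $\eta(x/R)e_n$, where $0\le\eta\in C_c^\infty(\R^n)$ equals $1$ near the origin, we find $\int_\Pi\eta(x/R)\,T_{nn}[z]=O(1/R)$. As $T_{nn}[v]$ is integrable on $\Pi$ for almost every $t$, we conclude that $\int_\Pi T_{nn}[v]\le0$ for almost every $t$. Integrating in $t$ and summing over the $n$ coordinate directions, we obtain
\[
0\ge\int\operatorname{tr}T[v]=n\theta\int F(v)-\nu\int|\nabla v|^p,
\]
which is~\eqref{eq:super}.

\emph{Conclusion.} Given $\phi\in\K$ and $k\ge1$, let $v_k$ minimize $J_\theta(v)+k\int(\phi-v)_+^2$ over $\K$. Since $\phi\le u$, the function $u$ is a supersolution of the Euler-Lagrange equation of this functional. Thus, by (b),
\[
-\Delta_pv_k=\theta f(v_k)+2k(\phi-v_k)_+ ,
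\]
and~\eqref{eq:super} applies to $v_k$. By minimality,
\[
J_\theta(\phi)\ge J_\theta(v_k)+k\int(\phi-v_k)_+^2\ge\Big(\frac{p^*}p-1\Big)\theta\int F(v_k)+k\int(\phi-v_k)_+^2 .
\]
Hence $(\phi-v_k)_+\to0$ in $L^2$, and Fatou's lemma gives $J_\theta(\phi)\ge(\frac{p^*}p-1)\theta\int F(\phi)$. This says that $p^*\theta\int F(\phi)\le\int|\nabla\phi|^p$.

We have shown that $\theta\Lambda\le1/p^*$ whenever $\theta\in(0,1]$ and $\theta\Lambda<1/p$. Since $p<p^*$, this forces $\Lambda\le1/p^*$. In particular $\theta=1$ is admissible, which gives the last assertion.
\end{proof}

The last sentence of Theorem~\ref{th:main} is contained in Lemma~\ref{lem:size}. For the rest of this section, $u$ is a positive solution of~\eqref{eq:auto} with $\inf u=0$. The constants $C,c,K$ may depend on $n$, $p$, $f$, and $u$, but never on the points and radii under consideration.

\subsection{Preliminary observations.}\label{step:prel}
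Define
\[
\rho(x)\coloneqq\inf_{y\in\R^n}\big(|x-y|+\ell(u(y))\big).
\]
This function is positive and $1$-Lipschitz, and $\rho\le\ell(u)$. By~\eqref{eq:P},
\begin{equation}\label{eq:pot}
0\le-u\,\Delta_pu\le p^*F(u)\le p^*(u/\rho)^p .
\end{equation}
The Harnack inequality and the gradient estimate then give
\begin{equation}\label{eq:harnack}
|\nabla u|\le Cu/\rho\ \text{ in }\R^n,\qquad u\ge c\,u(x)\ \text{ in }B_{\rho(x)/4}(x).
\end{equation}

We claim that for every $x\in\R^n$ and $k\ge1$ there is a point $y$ such that, with $s=u(y)$,
\begin{equation}\label{eq:pick}
B_{k\ell(s)}(y)\subseteq B_{8k\rho(x)}(x),\quad \ell(u)\ge\tfrac12\ell(s)\ \text{ in }B_{k\ell(s)}(y),\quad E(s)\ge ck^{-n\gamma}E(u(x)).
\end{equation}
Start from $y_0$ with $|y_0-x|+\ell(u(y_0))\le2\rho(x)$. If the second property fails at $y_j$, choose $y_{j+1}$ within distance $k\ell(u(y_j))$ of $y_j$ and with $\ell(u(y_{j+1}))<\frac12\ell(u(y_j))$. These points stay in $B_{6k\rho(x)}(x)$, so the process stops by continuity. The final point $y$ has the first two properties. By~\eqref{eq:harnack} and Lemma~\ref{lem:size} we have $s\ge ck^{-\gamma}u(x)$. The third property follows from~\eqref{eq:doubling} and the monotonicity of $E$.

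\subsection{Spheres across which $u$ decays quickly.}\label{step:sphere}
We call $B=B_R(y)$ a \emph{steep ball} if
\[
\nu u+(x-y)\cdot\nabla u<0\quad\text{on }\partial B .
\]
Since $\gamma>\nu$, every large ball concentric with a Talenti bubble is steep for that bubble. We show that the conclusion of Theorem~\ref{th:main} holds as soon as $u$ has a steep ball.

Let $B$ be steep and, without loss of generality, $y=0$. By Proposition~\ref{prop:key}, there is a minimizer $z$ of the energy among the functions in $\K$ that equal $u$ in $B$. It solves~\eqref{eq:auto} outside $B$ and is $C^1$ up to $\partial B$ from the outside. Let $e=x/|x|$. On $\partial B$, the exterior derivative satisfies $\partial_ez\le\partial_eu<-\nu u/R$, and the tangential gradients agree.

On $\partial B$, regard $P\cdot e$ as a function of the radial component $\xi_e$ of the gradient. Its derivative is $(R\xi_e+\nu u)\,\partial_{\xi_e}(a(\xi)\cdot e)$, which is negative for $\xi_e<-\nu u/R$. Hence $P[u]\cdot e\le P[z]\cdot e$ on $\partial B$, with equality only where $\partial_ez=\partial_eu$. As $z\in\mathcal D^{1,p}$ and $F(z)\in L^1$, the function $|P[z]|/|x|$ is integrable at infinity. We may therefore integrate~\eqref{eq:noether} outside $B$ and obtain
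\begin{equation}\label{eq:flux}
\int_{\partial B}P[u]\cdot e\le\int_{\partial B}P[z]\cdot e=-\int_{\R^n\setminus B}Q(z)\le0 .
\end{equation}
The left-hand side equals $\int_BQ(u)\ge0$, so all these quantities vanish.

It follows that $z$ is a positive $C^1$ solution in the whole of $\R^n$, with $Q(z)\equiv0$. Thus $f(s)=cs^{p^*-1}$ for $0\le s\le\sup z$, and $z$ is a multiple of a bubble by Theorem~A. Let $x_0$ be its center. At any point $x\ne x_0$ where $u=z$, we have $\nabla u=\nabla z\ne0$ and $u<\sup z$. By the strong maximum principle, $u=z$ near $x$. Since $\R^n\setminus\{x_0\}$ is connected and $u=z$ in $B$, we conclude that $u\equiv z$.

From now on, we assume that $u$ has no steep ball and look for a contradiction.

\subsection{Finding a definite amount of $Q$ near every point.}
We claim that there are $K\ge1$ and $c>0$ such that
\begin{equation}\label{eq:local}
\int_{B_{K\rho(x)}(x)}Q(u)\ge c\,E(u(x))\quad\text{for every }x\in\R^n .
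\end{equation}
If not, for every $k\ge1$ there is a point $x_k$ with
\[
\int_{B_{8k\rho(x_k)}(x_k)}Q(u)\le k^{-n\gamma-1}E(u(x_k)).
\]
Let $y_k$ and $s_k=u(y_k)$ be given by~\eqref{eq:pick}, and set
\[
u_k(x)\coloneqq\frac{u(y_k+\ell(s_k)x)}{s_k},\qquad F_k(s)\coloneqq\frac{F(s_ks)}{F(s_k)} .
\]
Let $f_k$, $Q_k$, and $G_k$ be the functions associated with $F_k$. Then $-\Delta_pu_k=f_k(u_k)$ and
\[
u_k(0)=1,\qquad F_k(u_k)\le2^pu_k^p\ \text{ in }B_k,\qquad\int_{B_k}Q_k(u_k)\le C/k .
\]
By (a), a subsequence of $u_k$ converges in $C^1_\loc$ to a positive function $u_\infty$.

We have $G_k(u_k(0))=1$ and
\[
\nabla\big(G_k(u_k)\big)=-\frac{Q_k(u_k)}{\nu\,u_k^{p^*+1}}\,\nabla u_k .
\]
The right-hand side is locally bounded and tends to $0$ in $L^1_\loc$. Hence $G_k(u_k)\to1$ locally uniformly, and
\[
f_k(u_k)=\frac{p^*F_k(u_k)-Q_k(u_k)/\nu}{u_k}\longrightarrow p^*u_\infty^{p^*-1}\quad\text{in }L^1_\loc .
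\]
By Theorem~A, $u_\infty$ is a multiple of a bubble, so it has a steep ball. Then so do $u_k$, for large $k$, and $u$. This contradiction proves~\eqref{eq:local}.

\subsection{Bounding the total amount of $Q$.}\label{step:total}
We show that
\begin{equation}\label{eq:total}
\int_{\R^n}Q(u)\le C\lim_{s\to0}E(s).
\end{equation}
Fix $R\le r<r'\le2R$ and set $h\coloneqq(r'-r)/4$ and $\tilde\rho\coloneqq\min\{\rho,h\}$. For $t\in(r,r+h)$, consider the layer and the cutoff
\[
L_t\coloneqq\{x\,|\,t<|x|<t+\tilde\rho(x)\},\qquad
\chi\coloneqq\min\Big\{1,\Big(1-\frac{|x|-t}{\tilde\rho}\Big)_{\!+}\Big\}.
\]
In $L_t$ we have $|\nabla\chi|\le2/\tilde\rho$. We apply~\eqref{eq:key} to $\chi u$, and we also test the equation with $\chi u$. Using~\eqref{eq:pot} and~\eqref{eq:harnack} in $L_t$, we get
\[
p^*\int_{B_t}F(u)\le\int_{B_t}|\nabla u|^p+C\int_{L_t}\frac{u^p}{\tilde\rho^{\,p}}
\le\int_{B_t}(-u\,\Delta_pu)+C\int_{L_t}\frac{u^p}{\tilde\rho^{\,p}} .
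\]
A point $x$ belongs to $L_t$ for a set of $t$ of measure at most $\tilde\rho(x)$. Averaging in $t$, we find
\begin{equation}\label{eq:cacc}
\int_{B_r}Q(u)\le\frac Ch\int_{B_{r+2h}}u^p\tilde\rho^{\,1-p} .
\end{equation}

We split the last integral by means of a parameter $\varepsilon\in(0,1/K)$. Suppose first that $\rho(x)\le\varepsilon h$. Since $u^p\rho^{n-p}\le E(u)$, inequality~\eqref{eq:local} gives
\[
u(x)^p\rho(x)^{1-p}\le C\int_{B_{K\varepsilon h}(x)}\frac{Q(u(y))}{|x-y|^{n-1}}\,dy .
\]
By Fubini's theorem, these points contribute at most $C\varepsilon\int_{B_{r'}}Q(u)$ to the right-hand side of~\eqref{eq:cacc}. We fix $\varepsilon$ so that $C\varepsilon\le\frac12$.

If instead $\rho(x)>\varepsilon h$, then~\eqref{eq:harnack} and Lemma~\ref{lem:size} give $u(x)\le C(R/h)^\gamma b_R$, where $b_R\coloneqq\min_{\overline B_{2R}}u$. The same lemma gives $b_R^pR^{n-p}\le CE(b_R)$. Altogether,
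\[
\int_{B_r}Q(u)\le\frac12\int_{B_{r'}}Q(u)+C\Big(\frac R{r'-r}\Big)^{p+\gamma p}E(b_R).
\]
The standard iteration lemma~\cite[Lemma~6.1]{giu} yields $\int_{B_R}Q(u)\le CE(b_R)$. Since $b_R\to0$ as $R\to\infty$, we obtain~\eqref{eq:total}.

\subsection{Blowing down.}
By~\eqref{eq:local} and~\eqref{eq:total}, the number $\mathcal Q\coloneqq\int_{\R^n}Q(u)$ is finite and positive, and $E_0\coloneqq\lim_{s\to0}E(s)>0$. Hence $G(s)$ has a finite limit $G_0>0$ as $s\to0$.

The right-hand side of~\eqref{eq:local} is at least $cE_0$. As $Q(u)$ is integrable, all the balls $B_{K\rho(x)}(x)$ must meet a fixed compact set. Therefore $\rho(x)\ge c|x|$ for large $|x|$. By~\eqref{eq:harnack}, the maximum and the minimum of $u$ on large spheres $\partial B_R$ are comparable, so that $u\to0$ at infinity. The inequality $F(u)\le(u/\rho)^p$ then gives $u\le C|x|^{-\nu}$. Moreover,
\[
\int_{B_R}Q(u)=\int_{\partial B_R}P[u]\cdot\frac x{|x|}\le CR^{n-p}\max_{\partial B_R}u^p ,
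\]
whence $u\ge c|x|^{-\nu}$ for large $|x|$.

Along a sequence $R\to\infty$, the functions $R^\nu u(Rx)$ converge in $C^1_\loc(\R^n\setminus\{0\})$. They solve~\eqref{eq:auto} with primitive $s^{p^*}G(R^{-\nu}s)$, which tends to $G_0s^{p^*}$. The integral of the corresponding $Q$ over $\{|x|>\varepsilon\}$ equals $\int_{|x|>\varepsilon R}Q(u)$, which tends to $0$. Thus the limit solves the critical equation with coefficient $p^*G_0$, and its Pohozaev flux across spheres centered at the origin is $\mathcal Q$. Multiplying it by a constant, we find a function $w$ such that
\begin{equation}\label{eq:w}
-\Delta_pw=w^{p^*-1}\ \text{ in }\R^n\setminus\{0\},\qquad c\le|x|^\nu w\le C,\qquad\int_{\partial B_r}P[w]\cdot\frac x{|x|}>0
\end{equation}
for every $r>0$. From here on $T$ and $P$ are defined with $F(s)=s^{p^*}/p^*$.

We have $|\nabla w|\le C|x|^{-\nu-1}$, so the flux of $a(\nabla w)$ across $\partial B_r$ is $O(r^\nu)$ as $r\to0$. Consequently, for every ball $B$ with $0\notin\partial B$ and outer normal $e$,
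\begin{equation}\label{eq:gauss}
\int_{\partial B}a(\nabla w)\cdot e=-\int_Bw^{p^*-1}<0 .
\end{equation}

\subsection{Radial symmetry of the limit.}
Let $\mathcal A$ be the open set of points $x\ne0$ such that $\nabla w(x)\ne0$ and the line $N_x\coloneqq x+\R\nabla w(x)$ misses the origin. To prove that $w$ is radial, it suffices to show that $\mathcal A$ is empty.

Let $x\in\mathcal A$ and let $\Pi$ be a hyperplane containing $N_x$ but not the origin. Let $H$ be the side of $\Pi$ not containing the origin, with inner normal $e_n$ after a rotation, and let $w^\sigma$ be the reflection of $w$ across $\Pi$. The function $\min\{w,w^\sigma\}$ is a bounded supersolution in $H$. Using (b) on an exhaustion of $H$, we find a solution $z$ in $H$ with $0\le z\le\min\{w,w^\sigma\}$ and $z=w$ on $\Pi$.

By (a) and scaling, both $T[z]$ and $T[w]$ are $O(|y|^{-n})$ as $|y|\to\infty$ in $H$. Being divergence free, both have zero flux across $\Pi$. Hence~\eqref{eq:tension} gives $\partial_nz=-|\partial_nw|$ on $\Pi$. As $\partial_nw(x)=0$, we get
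\[
\nabla z(x)=\nabla w(x)=\nabla w^\sigma(x)\ne0 .
\]
By Hopf's lemma, $z=w$ and $z=w^\sigma$ near $x$ in $H$. Thus $w$ is symmetric with respect to $\Pi$ near $x$.

The hyperplanes just considered are dense among those containing $N_x$. So the Taylor polynomials of $w$ at $x$ are invariant under all reflections fixing $N_x$. In particular, the level surface through $x$ is umbilic at $x$, and the tangential gradients of its mean curvature and of $|\nabla w|$ vanish at $x$. This holds at every point of $\mathcal A$. Therefore, near any $x\in\mathcal A$, the level sets of $w$ are pieces of concentric spheres or of parallel hyperplanes. That is, $w$ coincides near $x$ with a function $W$ of the form $\varphi(|\cdot-y|)$ or $\varphi(e\cdot\,)$. In the first case $y\in N_x$, so that $y\ne0$.

Continue $\varphi$, as a solution of the corresponding ODE, to the maximal interval on which $\varphi>0$ and $\varphi'\ne0$. Let $S$ be the resulting annulus or slab. The set of points of $S\setminus\{0\}$ near which $w=W$ is open. It is also relatively closed, because at its limit points $\nabla w=\nabla W\ne0$, and both functions are analytic there. Hence $w=W$ in $S\setminus\{0\}$.

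Since $w\to0$ at infinity, $S$ is not a slab. Thus $S=\{r_1<|\cdot-y|<r_2\}$, with $0\le r_1<r_2\le\infty$. Suppose that $r_i\in(0,\infty)$ for $i=1$ or $i=2$. As $w$ is positive and $C^1$ away from the origin, $\varphi$ and $\varphi'$ have finite limits at $r_i$, the first being positive. In particular $0\notin\partial B_{r_i}(y)$, since $w$ blows up at the origin. By maximality $\varphi'(r_i)=0$, which contradicts~\eqref{eq:gauss}. Hence $S=\R^n\setminus\{y\}$. But then $w$ is bounded near the origin, in contradiction with~\eqref{eq:w}. We conclude that $\mathcal A$ is empty.

\subsection{Deriving a contradiction.}
Write $w=|x|^{-\nu}\omega(\log|x|)$. By~\eqref{eq:gauss} we have $\zeta\coloneqq\nu\omega-\omega'>0$. The function $\omega$ is thus smooth, and the equation becomes
\[
\nu\zeta^{p-1}+(p-1)\zeta^{p-2}(\nu\omega'-\omega'')=\omega^{p^*-1}.
\]
Let $\omega_0\coloneqq\inf\omega>0$ and choose $t_k$ with $\omega(t_k)\to\omega_0$, $\omega'(t_k)\to0$, and $\liminf\omega''(t_k)\ge0$. The equation gives $\omega_0^{p^*}\le\nu^p\omega_0^p$. The flux in~\eqref{eq:w} does not depend on $r$ and is a positive multiple of
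\[
\frac{p-1}p\,\zeta^p+\frac{\omega^{p^*}}{p^*}-\nu\omega\zeta^{p-1}.
\]
Along $t_k$, this tends to $\omega_0^{p^*}/p^*-\nu^p\omega_0^p/p<0$, contradicting~\eqref{eq:w}.

Therefore $u$ has a steep ball, and Theorem~\ref{th:main} follows from~\ref{step:sphere}. \qed

\section{Proof of Theorem~\ref{th:pinch}}

\noindent
Suppose that $u$ is a positive solution of~\eqref{eq:main}. It is a supersolution of~\eqref{eq:auto}, and $f$ satisfies~\eqref{eq:P}. Hence $\inf u=0$ by Lemma~\ref{lem:size}, and~\eqref{eq:key} holds. Moreover,
\[
0\le-u\,\Delta_pu\le(1+\delta)\,\theta F(u).
\]
In particular~\eqref{eq:pot} is valid, and with it all of~\ref{step:prel} of Section~\ref{sec:2}.

The analogue of~\eqref{eq:local} for $F(u)$ is immediate. Given $x$, let $y$ and $s$ be as in~\eqref{eq:pick} with $k=1$. By the Harnack inequality, $u\ge cs$ in $B_{\ell(s)/2}(y)$. Thus, by~\eqref{eq:doubling},
\[
\int_{B_{8\rho(x)}(x)}F(u)\ge cF(s)\ell(s)^n\ge cE(u(x)).
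\]
Since $p^*F(u)+u\,\Delta_pu\ge cF(u)$, the derivation of~\eqref{eq:cacc} gives that inequality with $F(u)$ in place of $Q(u)$. The rest of~\ref{step:total} then applies without changes and yields
\[
\int_{\R^n}F(u)\le C\lim_{s\to0}E(s).
\]
As $F(s)/s^\theta$ is non-increasing, we have $E(s)\le Cs^{\nu(p^*-\theta)}$ for $s\le1$. The limit is therefore zero, which is impossible. \qed

\section{Proofs of Theorem~\ref{th:linear} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{th:linear}]
The lower bound is the monotonicity of $G$. If the upper bound fails, there are solutions $u_k$, with coefficients $\kappa_k$, deficits $\delta_k$, and suprema $M_k\le C_0$, such that
\begin{equation}\label{eq:contra}
G(M_k/4)-G(M_k/2)>k\delta_k .
\end{equation}
Since $G$ is bounded, $\delta_k\to0$. Choose $x_k$ with $u_k(x_k)/M_k\to1$ and set
\[
v_k(x)\coloneqq\frac{u_k(x_k+M_k^{-1/\nu}x)}{M_k},\qquad f_k(s)\coloneqq M_k^{1-p^*}f(M_ks).
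\]
Then $-\Delta_pv_k=\tilde\kappa_kf_k(v_k)$, with $1\le\tilde\kappa_k\le1+\delta_k$.

Along a subsequence, $f_k$ converges locally uniformly to a function that is positive in $(0,+\infty)$ and satisfies~\eqref{eq:P}. Also, $v_k$ converges in $C^1_\loc$ to a positive solution $v$ of the limiting equation, with $v(0)=\max v=1$. By Theorem~\ref{th:main}, $v$ is a multiple of a bubble centered at the origin. We can thus fix $0<r<R$ such that, for large $k$, the ball $B_R$ is steep for $v_k$, with $v_k>1/2$ in $\overline B_r$ and $v_k<1/4$ on $\partial B_R$.

The proof of~\eqref{eq:flux} only uses that $u$ is a $C^{1,\alpha}$ supersolution with $\inf u=0$. It therefore applies to $v_k$ and $f_k$. Combining it with~\eqref{eq:noether}, we get
\[
\int_{B_R}Q_k(v_k)\le\int_{B_R}(\tilde\kappa_k-1)f_k(v_k)\,(\nu v_k+x\cdot\nabla v_k)\le C\delta_k ,
\]
where $Q_k$ is associated with $f_k$. Along each radial segment from $\partial B_r$ to $\partial B_R$, the function $v_k$ takes all the values in $[\frac14,\frac12]$ and has uniformly bounded derivative. Hence
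\[
G(M_k/4)-G(M_k/2)=\int_{1/4}^{1/2}\frac{Q_k(s)}{\nu s^{p^*+1}}\,ds\le C\int_{B_R}Q_k(v_k)\le C\delta_k ,
\]
which contradicts~\eqref{eq:contra} for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $M_k\to\infty$. By our hypotheses, the functions $M_kf(M_ks)/F(M_k)$ converge locally uniformly in $[0,+\infty)$, along a subsequence. The limit $f_\infty$ is positive in $(0,+\infty)$ and satisfies $sf_\infty\le\theta_1F_\infty$. By Theorem~\ref{th:main}, the equation $\Delta_pv+f_\infty(v)=0$ has no positive solution in $\R^n$.

Suppose that (i) fails along a sequence of solutions $u_k$. We apply the doubling lemma of~\cite{pqs} to $1/\ell(\max\{u_k,1\})$. It provides points $y_k$ with $M_k\coloneqq u_k(y_k)\to\infty$, such that $B_{k\ell(M_k)}(y_k)$ lies in the domain of $u_k$ and $\ell(\max\{u_k,1\})\ge\ell(M_k)/2$ in this ball. Since $\ell(ts)\le t^{1-\theta_0/p}\ell(s)$ for $s,t\ge1$, the functions $u_k(y_k+\ell(M_k)x)/M_k$ are uniformly bounded in $B_k$. Along a subsequence they converge to a positive entire solution for $f_\infty$, which is a contradiction.

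If (ii) fails, we rescale in the same way at maximum points. The limit is a positive solution for $f_\infty$, either in $\R^n$ or in a half-space with zero boundary values, and it attains its maximum at an interior point. The first case has just been excluded. In the second, $f_\infty$ is Lipschitz in $[0,1]$ because $\theta_0>2$. The solution is then strictly increasing in the normal direction by~\cite{bcn}, so it has no interior maximum.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{bcn} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997).
\bibitem{bia} G. Bianchi, \emph{Non-existence of positive solutions to semilinear elliptic equations on $\R^n$ or $\R^n_+$ through the method of moving planes}, Comm. Partial Differential Equations 22 (1997).
\bibitem{cgs} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
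\bibitem{cmr} G. Catino, D. D. Monticelli, A. Roncoroni, \emph{On the critical $p$-Laplace equation}, Adv. Math. 433 (2023).
\bibitem{cmr2} G. Catino, D. D. Monticelli, A. Roncoroni, \emph{The Gagliardo-Nirenberg equation on Riemannian manifolds}, arXiv:2610.28218 (2026).
\bibitem{cl} W. Chen, C. Li, \emph{Classification of solutions of some nonlinear elliptic equations}, Duke Math. J. 63 (1991).
\bibitem{ccg} G. Ciraolo, M. Cozzi, M. Gatti, \emph{A quantitative study of radial symmetry for solutions to semilinear equations in $\R^n$}, arXiv preprint (2025).
\bibitem{cfm} G. Ciraolo, A. Figalli, F. Maggi, \emph{A quantitative analysis of metrics on $\R^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows}, Int. Math. Res. Not. (2018).
\bibitem{dmms} L. Damascelli, S. Merch\'an, L. Montoro, B. Sciunzi, \emph{Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\R^N$}, Adv. Math. 265 (2014).
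\bibitem{dln} D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, \emph{A priori estimates and existence of positive solutions of semilinear elliptic equations}, J. Math. Pures Appl. 61 (1982).
\bibitem{dms} M. Degiovanni, A. Musesti, M. Squassina, \emph{On the regularity of solutions in the Pucci-Serrin identity}, Calc. Var. Partial Differential Equations 18 (2003).
\bibitem{dsw} B. Deng, L. Sun, J. Wei, \emph{Sharp quantitative estimates of Struwe's decomposition}, Duke Math. J. 174 (2025).
\bibitem{fg} A. Figalli, F. Glaudo, \emph{On the sharp stability of critical points of the Sobolev inequality}, Arch. Ration. Mech. Anal. 237 (2020).
\bibitem{gnn} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Mathematical analysis and applications, Part A, Academic Press, 1981.
\bibitem{gs} B. Gidas, J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981).
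\bibitem{giu} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.
\bibitem{hkm} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.
\bibitem{lz} Y. Y. Li, L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003).
\bibitem{lieb} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988).
\bibitem{oai} OpenAI, \emph{The subcritical H\'enon-Lane-Emden conjecture}, preprint (2026), github.com/openai/math.
\bibitem{ou} Q. Ou, \emph{On the classification of entire solutions to the critical $p$-Laplace equation}, Math. Ann. (2025).
\bibitem{poh} S. I. Pohozaev, \emph{Eigenfunctions of the equation $\Delta u+\lambda f(u)=0$}, Soviet Math. Dokl. 6 (1965).
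\bibitem{pqs} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).
\bibitem{qs} P. Quittner, Ph. Souplet, \emph{Liouville theorems and universal estimates for superlinear elliptic problems without scale invariance}, Rev. Mat. Complut. (2025).
\bibitem{sciu} B. Sciunzi, \emph{Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$}, Adv. Math. 291 (2016).
\bibitem{sz} J. Serrin, H. Zou, \emph{Cauchy-Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. 189 (2002).
\bibitem{str} M. Struwe, \emph{Variational methods}, 4th ed., Springer, 2008.
\bibitem{tal} S. D. Taliaferro, \emph{Local behavior and global existence of positive solutions of $au^\lambda\le-\Delta u\le u^\lambda$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).
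\bibitem{tolk} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).
\bibitem{tru} N. S. Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. 20 (1967).
\bibitem{vet} J. V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations}, J. Differential Equations 260 (2016).
\bibitem{zhang} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113 (2026).
\end{thebibliography}

\end{document}
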